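\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\tN}{\widetilde N}
\newcommand{\tC}{\widetilde C}
\newcommand{\Mc}{\widetilde{\mathfrak M}_c}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Pseudofinite groups with a chain condition, without CFSG}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, without the classification of finite simple groups, that a non-abelian definably simple pseudofinite group is a (twisted) Chevalley group if it has finite centraliser dimension or satisfies the chain condition icc$^0$. No dimension function is assumed. The result covers all such groups with a simple theory, and shows that large finite simple groups with bounded centraliser chains are of Lie type. The main step is a direct construction of a $BN$-pair in characteristic $2$. For odd characteristic we quote results on finite groups of component type.
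\end{abstract}

\maketitle

\section{Introduction}

An infinite group is \emph{pseudofinite} if it is a model of the first-order theory of finite groups. By theorems of Wilson \cite{Wi} and Ryten \cite{Ry}, the simple ones are the (twisted) Chevalley groups over pseudofinite fields. U\u{g}urlu \cite{Ug} extended this to definably simple groups of finite centraliser dimension. These results start from the classification of finite simple groups (CFSG). Since their conclusion disregards any finite set of finite groups, one would like to reach it by other means.

Larsen and Pink \cite{LP} did so for linear groups. For abstract groups the problem was raised, in small rank, by Elwes, Jaligot, Macpherson and Ryten \cite{EJMR}. Karhum\"aki and Wagner \cite{KW} solved it for groups which have an additive and fine dimension and are of dimension at most $3$. They then asked whether a non-abelian definably simple pseudofinite group can be shown, without CFSG, to have such a dimension \cite[Question 1.3]{KW}.

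Some hypothesis is necessary, as infinite ultraproducts of alternating groups are definably simple and not finite-dimensional. We show that either of the two usual chain conditions suffices. The \emph{centraliser dimension} of a group is the supremum of the lengths of its chains of centralisers. A group satisfies \emph{icc$^0$} if for every uniformly definable family of subgroups there is an $m$ such that no chain $H_0\ge H_0\cap H_1\ge\dots\ge H_0\cap\dots\cap H_m$ formed from the family has all its indices at least $m$.

\begin{theorem}[Without CFSG]\label{th:main}
For a non-abelian definably simple pseudofinite group $G$ the following are equivalent.
\begin{enumerate}
\item $G$ has finite centraliser dimension.
\item $G$ satisfies icc$^0$.
\item $G$ is finite-dimensional with additive and fine dimension.
\item $G$ is isomorphic to a (twisted) Chevalley group over a pseudofinite field.
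\end{enumerate}
\end{theorem}

So the identification in \cite{KW} holds in every dimension, and the existence of the dimension becomes a conclusion. We also obtain a form of the Larsen--Pink theorem on simple groups in which no representation is given.

\begin{corollary}[Without CFSG]\label{cor:finite}
For each $k$, all but finitely many non-abelian finite simple groups of centraliser dimension at most $k$ are of Lie type.
\end{corollary}

The second part of the next corollary was proved with CFSG by Macpherson and Tent \cite{MT}.

\begin{corollary}[Without CFSG]\label{cor:stable}
A non-abelian definably simple pseudofinite group with a simple theory is a (twisted) Chevalley group over a pseudofinite field. A stable pseudofinite group is soluble-by-finite.
\end{corollary}

As in \cite{KW}, working without CFSG allows the use of individual theorems which were proved before the classification and make no assumption that simple sections are known. Those we use are listed in Section~\ref{sec:finite}. One of them, Fact~\ref{f:odd}, is far heavier than anything quoted in \cite{KW}. It includes the Unbalanced Group Theorem and the standard form results in odd characteristic, and we do not simplify that part of finite group theory. What we dispense with is the classification of the groups of characteristic $2$ type, including the quasithin groups. It is replaced by the following theorem, whose proof does not use Fact~\ref{f:odd}.

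\begin{theorem}[Without CFSG]\label{th:even}
Let $G$ be an ultraproduct of finite simple groups which has finite centraliser dimension or satisfies icc$^0$. If the ultraproduct of their Sylow $2$-subgroups is infinite and of finite exponent, then almost all of them are of Lie type in characteristic $2$.
\end{theorem}

This is a pseudofinite counterpart of the even type theorem of Alt\i nel, Borovik and Cherlin \cite{ABC}, and we borrow its plan: weak embedding, pushing up, amalgams, and Niles' construction of a $BN$-pair \cite{Ni}. Here there is no rank to induct on, and there are no connected components. We use instead the fact that the almost normaliser of a $2$-subgroup normalises a $2$-subgroup which almost contains it.

We do not recover Wilson's theorem in full. By Theorem~\ref{th:main}, what remains is the following.

\begin{question}
Is there a proof without CFSG that every simple pseudofinite group has finite centraliser dimension?
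\end{question}

Section~\ref{sec:back} collects the quoted results and Section~\ref{sec:proofs} contains the proofs.

\section{Background results}\label{sec:back}

For a finite group $X$ we write $O(X)$ for the largest normal subgroup of odd order, $E(X)$ for the product of the components and $X^\infty$ for the last term of the derived series. A \emph{$2$-component} is a perfect subnormal subgroup $L$ with $L/O(L)$ quasisimple, and the \emph{$2$-layer} is the product of the $2$-components. A $2$-subgroup $D$ is \emph{radical} if $D=O_2(N_X(D))$. In that case $D$ contains every $2$-subgroup normalised by $N_X(D)$. A \emph{Bender group} is one of ${\rm SL}_2(q)$, ${\rm Sz}(q)$, ${\rm SU}_3(q)$, ${\rm PSU}_3(q)$, where $q>2$ is a power of $2$. We omit the subscript from normalisers and centralisers taken in the ambient group.

\subsection{Results from finite group theory}\label{sec:finite}
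In this subsection $X$ is a finite group with Sylow $2$-subgroup $S$. We freely use the Feit--Thompson and Brauer--Fowler theorems, and the standard properties of groups of Lie type \cite{GLS}.

\begin{fact}[Bender \cite{Be}]\label{f:bender}
If $X$ has a strongly embedded subgroup and $2$-rank at least $2$, then $X/O(X)$ has a normal Bender subgroup of odd index.
\end{fact}

\begin{fact}[Alperin, Goldschmidt \cite{Go1}]\label{f:alperin}
Let $\mathcal A$ consist of $S$ and of those $D\le S$ for which $Z(D)$ is a Sylow $2$-subgroup of $C(D)$ and $N(D)/D$ has a strongly embedded subgroup. A subgroup which contains $N(D)$ for all $D\in\mathcal A$ controls fusion in $S$.
\end{fact}

Note that the members of $\mathcal A$ are radical.

\begin{fact}[Goldschmidt \cite{Go2}]\label{f:gold}
Let $A\le S$ be abelian and strongly closed, and let $J$ be its normal closure. Then $J/O(J)$ is a central product of an abelian $2$-group and of quasisimple groups whose simple quotients are Bender groups or have Sylow $2$-subgroups of order at most $8$.
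\end{fact}

\begin{fact}[Holt \cite{Ho}]\label{f:holt}
Let $X$ be simple and transitive on a set with more than one point. If an involution of $Z(S)$ fixes exactly one point, then $X$ is a Bender group or an alternating group.
\end{fact}

\begin{fact}\label{f:comp}
\begin{enumerate}
\item \emph{(Gorenstein--Walter \cite{GW})} If $D\le C$ are $2$-subgroups, then the $2$-layer of $C_X(C)$ lies in that of $C_X(D)$.
\item \emph{(Aschbacher \cite{As1}, Aschbacher--Seitz \cite{AS})} Let $O(X)=1$ and let $L\le X$ be a Bender group with $q>8$. Suppose that $C(L)$ has $2$-rank at least $2$, and that $L$ is a component of $C(t)$ for every involution $t\in C(L)$. Then $L$ is a component of $X$.
\end{enumerate}
\end{fact}

In (2), $L$ would otherwise be a standard subgroup by \cite{As1}, and it does not occur in the list of \cite{AS}. The next fact is a case of the local $C(G,T)$ theorem, going back to Baumann and Niles.

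\begin{fact}[See \cite{BHS}]\label{f:push}
Suppose that $C(O_2(X))\le O_2(X)$, that $X/O_2(X)$ is a Bender group with $q>8$, and that no non-trivial characteristic subgroup of $S$ is normal in $X$. Put $E=O^2(X)$ and $V=O_2(E)$. Then $E/V\cong{\rm SL}_2(q)$, the group $V$ is elementary abelian, and $V/C_V(E)$ is the natural module.
\end{fact}

\begin{fact}[Delgado--Stellmacher {\cite[Theorem A]{DS}}]\label{f:DS}
Let $X=\langle X_1,X_2\rangle$, where $B=X_1\cap X_2$ contains no non-trivial normal subgroup of $X$. Put $R_i=O_2(X_i)$. Suppose that $C_{X_i}(R_i)\le R_i$ and $X_i=P_iB$, where $R_i\le P_i\unlhd X_i$, the quotient $P_i/R_i$ is a Bender group with $q>8$, and $P_i\cap B$ is the normaliser in $P_i$ of a Sylow $2$-subgroup. Then there is a simple group $X_0$ of Lie type, of rank $2$ and characteristic $2$, such that the amalgam $X_1\ge B\le X_2$ is isomorphic to that of a Borel subgroup and the two maximal parabolic subgroups above it in a group between $X_0$ and ${\rm Aut}(X_0)$.
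\end{fact}

\begin{fact}[Tits \cite{Ti}, Fong--Seitz \cite{FS}]\label{f:BN}
If $X$ is simple and has an irreducible $BN$-pair of rank at least $2$ with $B=O_2(B)(B\cap N)$, then $X$ is of Lie type in characteristic $2$.
\end{fact}

The last fact is used only in Section~\ref{sec:end}. Accounts of its proof are given in \cite{Gor} and \cite[Chapter 1]{ALSS}. All we need to know about standard subgroups is that they are components of centralisers of involutions.

\begin{fact}\label{f:odd}
There is a constant $n_0$ with the following property. Let $X$ be non-abelian simple of order greater than $n_0$, and neither alternating nor of Lie type. Then:
\begin{enumerate}
\item $S$ has a normal elementary abelian subgroup of order $8$ \emph{(MacWilliams, Gorenstein--Harada \cite{GH})};
\item $O(C(t))=1$ for every involution $t$ \emph{(the Unbalanced Group Theorem)};
\item the simple quotient of any component of the centraliser of an involution is a section of a standard subgroup \emph{(Aschbacher \cite{As1}, Foote \cite{Fo})};
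\item no standard subgroup has a simple quotient of Lie type over a field of odd order greater than $n_0$ \emph{(\cite{As2,AS,Fi,Ha,Wal})}.
\end{enumerate}
\end{fact}

\subsection{Pseudofinite groups}
A \emph{hyperfinite} group is an ultraproduct $G=\prod_{i\in\mathbb N}G_i/\mathcal U$ of finite groups, with $\mathcal U$ non-principal. Every pseudofinite group is elementarily equivalent to one, and both of our chain conditions are preserved by elementary equivalence.

Subgroups of $G$ are \emph{internal}, that is, ultraproducts of subgroups of the $G_i$, unless we call them abstract. Notions of finite group theory, such as generation, $2$-subgroup, odd order, cyclic, simple and component, are read coordinatewise. Thus the facts above apply to $G$. The words \emph{finite}, \emph{finite exponent}, \emph{nilpotent} and \emph{soluble} keep their ordinary meaning. By \emph{saturation} we mean that a countable family of internal sets with the finite intersection property has a common point.

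A \emph{large} Bender group $L$ is one for which $q$ is infinite. Let $T$ be a Sylow $2$-subgroup of $L$. We use the following standard properties without comment.
\begin{enumerate}[-]
\item $L$ is doubly transitive on its Sylow $2$-subgroups, which intersect trivially. The only maximal subgroup containing $T$ is $N_L(T)=T\rtimes K$. The group $K$ is cyclic and normalises exactly two Sylow $2$-subgroups.
\item The involutions of $T$ are the non-trivial elements of $Z(T)$, and $K$ permutes them transitively. Finitely many conjugates of an involution generate $L$.
\item $K$ acts on $T/\Phi(T)$ by scalars, with finite kernel. Its subgroups of finite index act irreducibly there.
\item The Schur multiplier of $L/Z(L)$ has order $1$ or $3$. The group ${\rm Out}(L)$ is soluble, and its $2$-subgroups are cyclic.
\end{enumerate}

\subsection{Commensurability and chain conditions}
As in \cite{KW}, $H\lesssim K$ means that $|H:H\cap K|$ is finite, and $H\simeq K$ means $H\lesssim K\lesssim H$. The \emph{almost normaliser} $\tN(H)=\{g:H^g\simeq H\}$ and the \emph{almost centraliser} $\tC(H)=\{g:H\lesssim C(g)\}$ are in general only abstract subgroups.

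Let $c(G)$ be the supremum of the lengths of chains of centralisers of finite tuples in which all indices are infinite. A hyperfinite group satisfies the condition $\Mc$ of \cite{KW} exactly when $c(G)$ is finite. This follows from either of our chain conditions. The number $c$ does not increase on passing to a subgroup, and is unchanged on factoring out a finite normal subgroup.

\begin{fact}\label{f:almost}
Let $G$ be hyperfinite with $c(G)$ finite, and let $H,K\le G$.
\begin{enumerate}
\item \emph{(\cite[Theorems 2.17 and 2.27]{He}, see \cite[Section 2]{HK})} $\tC(H)$ is internal, and $H\lesssim\tC(K)$ if and only if $K\lesssim\tC(H)$. If $H$ normalises $K$ and each lies in the almost centraliser of the other, then $[H,K]$ is finite.
\item \emph{(\cite[Section 3]{He})} Under icc$^0$, every nilpotent subgroup is almost contained in a definable nilpotent subgroup.
\item \emph{(Schlichting, see \cite[Section 2]{KW})} Under icc$^0$, every definable subgroup $N$ is commensurable with a definable subgroup normalised by $\tN(N)$.
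\end{enumerate}
\end{fact}

The iterated centralisers of $D\le G$ are defined by $C^0(D)=1$ and
$$C^{k+1}(D)=\Big\{g\in\bigcap_{j\le k}N(C^j(D)):[g,D]\subseteq C^k(D)\Big\}.$$

\begin{fact}\label{f:bryant}
\begin{enumerate}
\item \emph{(Bryant \cite{Br}, see \cite[Section 2]{AB})} If $D_1\le D$ and $C(\gamma_k(D_1))=C(\gamma_k(D))$ for all $k\le n$, then $C^n(D_1)=C^n(D)$.
\item \emph{(Wagner \cite{Wag})} In a group of finite centraliser dimension, the bounded left Engel elements form a nilpotent subgroup.
\end{enumerate}
\end{fact}

\section{Proofs of the results}\label{sec:proofs}

Finite centraliser dimension is not inherited by quotients. We begin by extracting from the chain conditions three properties which are.

\subsection{Restrained groups}

\begin{definition}
A hyperfinite group $G$ is \emph{restrained} if the following hold.
\begin{enumerate}[(R1)]
\item For some $n\in\mathbb N$, almost no $G_i$ has a section which is a direct product of $n$ non-nilpotent groups.
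\item Every $2$-subgroup has a nilpotent subgroup $D_0$ of finite index such that $D_0/Z(D_0)$ has finite exponent.
\item Let $\cF$ be any non-empty family of $2$-subgroups closed under pairwise intersection. Then there is a $2$-subgroup which almost contains a member of $\cF$ and is normalised by every $g$ with $\cF^g=\cF$.
\end{enumerate}
\end{definition}

Applied to the $2$-subgroups commensurable with a given $D$, (R3) says that $\tN(D)$ normalises a $2$-subgroup which almost contains $D$. By (R1), a restrained group has finitely many components, and it involves no alternating group of infinite degree and no group of infinite Lie rank.

\begin{lemma}
Sections of restrained groups are restrained.
\end{lemma}

\begin{proof}
Only (R3) for a quotient $\bar G$ needs an argument. Given a family $\bar\cF$ in $\bar G$, fix $\bar D_0\in\bar\cF$ and a Sylow $2$-subgroup $D_0$ of its preimage. For $\bar D\in\bar\cF$ inside $\bar D_0$, let $D$ be the preimage of $\bar D$ in $D_0$. It is a Sylow $2$-subgroup of the full preimage. Let $\cF$ consist of the $2$-subgroups which contain some such $D$.

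Suppose that $\bar g$ stabilises $\bar\cF$, and put $\bar D=\bar D_0\cap\bar D_0^{\bar g^{-1}}$. By Sylow's theorem $\bar g$ has a lift $g$ with $D^g\le D_0$, and then $g$ stabilises $\cF$. So the image of the subgroup given by (R3) for $\cF$ is as required.
\end{proof}

A finite $2$-group acts nilpotently on any elementary abelian $2$-group. This has the following consequence.
\begin{quote}
$(*)$ If $X/Z(X)$ is a soluble $2$-group of finite exponent, then every element of $X$ is bounded left Engel. If moreover $X$ is nilpotent-by-finite, then it is nilpotent.
\end{quote}

The proof of (R1) below adapts a coprime action argument of Khukhro \cite{Kh}. The first step for (R2) follows \cite{HK}, and the use of iterated centralisers is suggested by \cite{AB}.

\begin{proposition}\label{p:restrained}
A hyperfinite group $G$ which has finite centraliser dimension or satisfies icc$^0$ is restrained.
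\end{proposition}

\begin{proof}
\emph{Step 1: (R1).} Suppose that (R1) fails. Passing to sections of the factors, we find a section $H/N=\prod_{j\in I}V_j\rtimes C_j$ with $I$ infinite and internal. Here $V_j$ is a non-trivial elementary abelian $p_j$-group, and $C_j$ has prime order $r_j\ne p_j$ and no non-trivial fixed point on $V_j$. A random choice gives an internal set $\pi$ of primes such that $p_j\in\pi$ and $r_j\notin\pi$ for at least a quarter of the indices. Discard the other indices and take $H$ minimal, so that $N\le\Phi(H)$.

Coordinatewise, $H$ is now soluble and the preimage of $\prod V_j$ is nilpotent. Let $A$ be the Hall $\pi$-subgroup of this preimage. Choose disjoint infinite internal sets $I_1,I_2,\ldots\subseteq I$. In a Hall $\pi'$-subgroup of $H$ covering $\prod C_j$, choose elements $x_m$ whose images have support $I_m$. By coprime action, $C_A(x_1,\dots,x_m)$ maps onto the product of the $V_j$ with $j\notin I_1\cup\dots\cup I_m$. So $c(G)$ is infinite, a contradiction.

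\emph{Step 2: (R3) for a family $\cF$ with a nilpotent member.} We may close $\cF$ under subgroups of finite index.

Assume first that $G$ has finite centraliser dimension. Inside a member of class $n$, choose $D\in\cF$ with $C(\gamma_k(D))$ maximal for all $k\le n$. If $\cF^g=\cF$, then Fact~\ref{f:bryant}(1) gives $C^n(D)=C^n(D\cap D^g)=C^n(D^g)$. The groups $DC^k(D)$ form a subnormal series from $D$ to $C^n(D)$. So $O_2(C^n(D))$ contains $D$ and is as required.

Assume now icc$^0$. Let $N$ be a definable nilpotent group which almost contains a member of $\cF$. Among the finite intersections of its conjugates under the stabiliser of $\cF$, take $N_0$ minimal up to finite index. Then $N_0$ almost contains a member of $\cF$, and the stabiliser lies in $\tN(N_0)$. Apply Fact~\ref{f:almost}(3) and pass to the Fitting subgroup. We obtain a \emph{definable nilpotent} group $N_1\simeq N_0$ normalised by the stabiliser, and $O_2(N_1)$ is as required.

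\emph{Step 3: (R2).} This will also complete (R3). Let $S$ be a $2$-subgroup, and put $Z=\tC_S(S)$ and $S_1=\tC_S(Z)$. By Fact~\ref{f:almost}(1), $S_1$ has finite index and $F=[Z,S_1]$ is finite. Elements of $S_1/F$ with finitely many conjugates are central. If $S_1/F$ is not abelian, take a non-central element of its second centre whose square is central, and let $C/F$ be its centraliser. Thus
\begin{quote}
$(**)$ either $S_1'$ is finite, or there is $C\unlhd S_1$ with $S_1/C$ elementary abelian and $c(C)<c(S)$.
\end{quote}
By induction on $c(S)$, some term $A=\Phi^n(S)$ of the Frattini series, with $n$ finite, is abelian.

The locally finite group $S/A$ acts on $A\otimes\mathbb Q$. If the image were infinite, it would contain elementary abelian subgroups of every finite rank $m$. Take $m$ independent characters of such a subgroup occurring in $A\otimes\mathbb Q$, and let $x_1,\dots,x_m$ be the dual basis. Then all indices in the chain $C_A(x_1,\dots,x_j)$ are infinite, which is impossible for large $m$. So the image is finite. By saturation the kernel is $S_0=C_S(A^{2^m})$ for some finite $m$, and $S_0/Z(S_0)$ is soluble of finite exponent.

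It remains to show that $S$ is nilpotent when $S/Z(S)$ has finite exponent. For finite centraliser dimension this follows from $(*)$ and Fact~\ref{f:bryant}(2). Under icc$^0$ we use induction on $c(S)$. By $(*)$ and $(**)$, we may assume that $S$ has a nilpotent normal subgroup $C$ with $S/C$ elementary abelian. Step 2 gives a definable nilpotent group $N$, normalised by $S$, such that $C_0=C\cap N$ has finite index in $C$. It suffices to show that $S$ acts nilpotently on each factor $V$ of the series $C\cap Z_j(N)$.

This action takes place in a definable section of $G$, where $c$ is finite. So there is a finite tuple $\bar x$ in $S$ with $C_V(\bar x)$ minimal up to finite index. The group $X=C\langle\bar x\rangle$ is normal in $S$ and is nilpotent by $(*)$. Let $0=W_0<W_1<\dots<W_r=V$ be the upper $X$-central series of $V$. Every element of $S$ almost centralises $W_1$. By Fact~\ref{f:almost}(1), $W=\tC_{W_1}(S)$ has finite index in $W_1$ and $[W,S]$ is finite. So $S$ acts nilpotently on $W_1$. Finally, $W_{j+1}/W_j$ embeds $S$-equivariantly in ${\rm Hom}(X/C_0,W_j/W_{j-1})$, and $X/C_0$ is finite. Hence $S$ acts nilpotently on every $W_{j+1}/W_j$.
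\end{proof}

\subsection{Useful lemmas}
Call a restrained group \emph{even} if its Sylow $2$-subgroups have finite exponent. Until Section~\ref{sec:end}, $Y$ is an even group with Sylow $2$-subgroup $S$. By $(*)$, $S$ is nilpotent. Its infinite sections have infinite $2$-rank.

\begin{lemma}\label{l:basic}
\begin{enumerate}
\item If $D$ is a radical $2$-subgroup, then $\tN(D)$ is internal, $D^\circ:=O_2(\tN(D))$ has finite index in $D$, and $\tN(D)=N(D^\circ)$.
\item Let $D$ have infinite index in a $2$-subgroup $C$. Then $D$ has infinite index in some subgroup of $C$ contained in $\tN(D)$. If $D$ is radical, then $N_C(D)/D$ is infinite.
\item A $2$-subgroup which normalises a subgroup of odd order induces a finite group on it. If $L/O(L)$ is a large Bender group, then so is $L^\infty$.
\item Let $N(S)\le M<Y$, and let $D\le M$ be a $2$-subgroup of maximal order with $N(D)\not\le M$. Then $N_M(D)/D$ is strongly embedded in $N(D)/D$, and $D$ is radical.
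\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $2$-subgroup given by (R3) is normalised by $N(D)$, so it lies in $D$, with finite index. Its normaliser is therefore $\tN(D)$. The same applies to $D^\circ$.

(2) Take $k$ maximal with $Z_k(C)\lesssim D$. Then $DZ_{k+1}(C)$ normalises $DZ_k(C)\simeq D$, which gives the first statement. If $D$ is radical, then $Z_{k+1}(C)$ acts on the finite group $DZ_k(C)/D^\circ$. So a subgroup of finite index in $Z_{k+1}(C)$ normalises $D$.

(3) If an elementary abelian group of order $2^m$ acts faithfully on a group of odd order, then by Thompson's dihedral lemma the semidirect product contains a direct product of $m$ non-nilpotent dihedral groups. So the first statement follows from (R1). In the second, $C_L(O(L))$ therefore covers $L/O(L)$, and $L^\infty$ is quasisimple.

(4) $D$ is not a Sylow subgroup of $M$. So $N_M(D)/D$ is a proper subgroup of even order, and it contains the normaliser of each of its non-trivial $2$-subgroups.
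\end{proof}

\begin{lemma}\label{l:rankone}
If $L\le Y$ is a large Bender group with a Sylow $2$-subgroup $T$ of finite index in $S$, then $L\unlhd Y$.
\end{lemma}

\begin{proof}
Put $Z=Z(T)$ and $N_L(T)=TK$. The intersection $Z_0$ of $Z$ with the core of $T$ in $S$ is normal in $S$ and has finite index in $Z$.

We claim that $Z\lesssim D$ for each $D$ in the family $\mathcal A$ of Fact~\ref{f:alperin}. Suppose not. As $Z$ centralises $D\cap T$, it normalises $D^\circ$. The finite $2$-group $D/D^\circ$ has infinitely many fixed points on $Z_0D^\circ/D^\circ$, so $N_Z(D)D/D$ is infinite. By Fact~\ref{f:bender} and Lemma~\ref{l:basic}(3), $N(D)/D$ has a large normal Bender subgroup $P/D$ of odd index. Take $z\in N_Z(D)\setminus D$. It centralises a subgroup of finite index in each chief factor of $P$ within $D$, and finitely many of its conjugates generate $P/D$. So these factors are all central, and $O^2(P)$ centralises $D$. This contradicts $D\in\mathcal A$.

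For $g\in N(D)$ we now have $Z^g\lesssim D\lesssim T$, whence $Z^g\simeq Z$. By (R3), $\tN(Z)$ normalises a $2$-subgroup $Q$ with $Z\lesssim Q$. Then $Q\unlhd S$ and $N(Q)$ controls fusion, so $A=Z(Q)$ is strongly closed. The non-trivial normal subgroup $Z_0\cap Q$ of $Q$ meets $A$, and $K$ normalises $A$. Hence $Z\le A$.

By Fact~\ref{f:gold} and Lemma~\ref{l:basic}(3), $L/Z(L)$ is involved in a large Bender component $L_1$ of $Y$. Comparing orders, $S\cap L_1$ has finite index in $S$. So $L_1$ is normal, $Y/L_1$ has finite Sylow $2$-subgroups, and $L\le L_1$. Let $T_1$ be the Sylow $2$-subgroup of $L_1$ containing $T$. Then $K$ acts on $T_1/\Phi(T_1)$ as an infinite group of scalars, so the finite quotient $T_1/T\Phi(T_1)$ is trivial. Thus $T=T_1$ and $L=L_1$.
\end{proof}

A proper subgroup $M<Y$ is \emph{weakly embedded} if it has infinite $2$-subgroups and contains the normaliser of each of them. It then contains a Sylow $2$-subgroup of $Y$.

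\begin{lemma}\label{l:weak}
If $Y$ has a weakly embedded subgroup $M$, then $Y$ has a large normal Bender subgroup $L$ with $S\cap L\simeq S$.
\end{lemma}

\begin{proof}
We may assume $S\le M$. Choose $F\unlhd S$ maximal with $N(F)\not\le M$; it is finite. By Lemma~\ref{l:rankone} we need not prove that $L$ is normal. Large Bender subgroups lift through finite normal $2$-subgroups and through normal subgroups of odd order. So we may replace $Y$ by $N(F)/F$. Now $O(Y)\le M$ by Lemma~\ref{l:basic}(3), and we may factor it out too. Thus $O(Y)=1$, and $M$ contains the normaliser of every non-trivial normal subgroup of $S$.

Let $L$ be a minimal normal subgroup of $Y$. Since $Y=L\,N(S\cap L)$, we have $L\not\le M$. Apply Lemma~\ref{l:basic}(4) to $M\cap LS<LS$. The resulting group $D$ is finite, so $N_{LS}(D)/D$ has infinite Sylow $2$-subgroups by Lemma~\ref{l:basic}(2). By Fact~\ref{f:bender}, $L$ involves a large Bender group. So the simple factors of $L$ have infinite Sylow $2$-subgroups. If there were several, each would centralise an infinite subgroup of $S$ and lie in $M$. Hence $L$ is simple. For the same reason $C_S(L)$ is finite.

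The members of $\mathcal A$ are infinite by Lemma~\ref{l:basic}(2), so $M$ controls fusion. An involution $z\in Z(S)\cap L$ has $C(z)\le M$, and therefore fixes only one coset of $M$. By Fact~\ref{f:holt} and (R1), $L$ is a large Bender group. The image of $S$ in ${\rm Out}(L)$ is cyclic of finite exponent, so $S\cap L\simeq S$.
\end{proof}

\subsection{Pushing up}

\begin{definition}
Let $P\le Y$ and $R=O_2(P)$. We call $P$ a \emph{rank one subgroup} if $P/R$ is a large Bender group, $\tN(R)$ normalises $P$, and $N(P)/P$ has finite Sylow $2$-subgroups.
\end{definition}

In this case $\tN(R)=N(R)=N(P)$, and $R$ determines $P$. The group $O_2(N(R))$ is radical and finite over $R$, and $P\,O_2(N(R))$ is again a rank one subgroup. If $Q\le R$ is normal in $P$, then $P/Q$ is a rank one subgroup of $N(Q)/Q$.

In the next three lemmas $P$ is a rank one subgroup with Sylow $2$-subgroup $T$. We write $R=O_2(P)$, $E=O^2(P)$ and $N_P(T)=T\rtimes K$. Note that $E$ is perfect and contains $K$.

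\begin{lemma}\label{l:component}
If $[E,R]=1$, then $E$ is a component of $Y$.
\end{lemma}

\begin{proof}
Here $E$ is a large Bender group. It centralises $R_1=O_2(N(R))$. Let $C\ge R_1$ be a Sylow $2$-subgroup of $C_Y(E)$. Since $C\cap P=R$, the group $N_C(R_1)/R$ is finite. So $C\simeq R$ by Lemma~\ref{l:basic}(2), and $\tN(C)$ normalises $E$.

Suppose that $E$ is not a component. Choose $D\le C$ of maximal order such that $E$ is not subnormal in $C_Y(D)$. Then $D$ has infinite index in $C$. By Fact~\ref{f:comp}(1), $E$ lies in the $2$-layer $J$ of $C_Y(D)$, and it is not subnormal in $J$. Now $O_2(N(D))$ centralises $J$, since $J$ is perfect and $O_2(J)\le Z(J)$. By maximality $D$ is radical. Hence $N_C(D)/D$ is infinite.

In $\bar Y=N(D)/D$ the group $\bar E$ is not subnormal. If an involution $\bar t$ centralises $\bar E$, then the preimage of $\langle\bar t\rangle$ centralises $E$, so by maximality $\bar E$ is a component of $C_{\bar Y}(\bar t)$. Some such involution centralises $O(\bar Y)$, by Lemma~\ref{l:basic}(3), and therefore so does $\bar E$. These properties thus pass to $\bar Y/O(\bar Y)$, where they contradict Fact~\ref{f:comp}(2).
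\end{proof}

\begin{lemma}\label{l:push}
\begin{enumerate}
\item The set $\Omega$ of $N(T)$-conjugates of $R$ is finite.
\item If $g\in N(T)$ and $[g,K^0]\le T$ for some $K^0$ of finite index in $K$, then $g$ normalises $R$.
\item $T$ has finite index in a Sylow $2$-subgroup of $Y$. If $R=O_2(N(R))$, then $T$ is radical.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2), let $Q$ be the largest subgroup of $T$ normal in both $P$ and $N(T)$. Passing to $N(Q)/Q$, we assume $Q=1$.

Suppose first that $[E,R]=1$. Then $E$ is one of the finitely many components of $Y$, and $R=C_T(E)$. This gives (1). If $g$ is as in (2) and $E^g\ne E$, then $(K^0)^g$ centralises $E$. So $K^0T=(K^0)^gT$ induces a $2$-group on $E$, which is false.

Suppose now that $[E,R]\ne1$. Then $C_P(R)=Z(R)\times O(P)$, where $O(P)$ embeds in $Z(P/R)$. Fact~\ref{f:push} applies to $P/O(P)$. Hence $P/R\cong{\rm SL}_2(q)$, the group $V=O_2(E)$ is elementary abelian, and $V/C_V(E)$ is natural. We have $V=[V,E]=[R,E]$, and the three subgroups lemma gives $[V,R]=1$. So $R=C_T(V)$. For $e\in E$ the map $r\mapsto[r,e]$ is a homomorphism from $R$ to $V$, so $\Phi(R)$ centralises $E$. Let $V_0$ be the preimage of the fixed space of $T$ on $V/C_V(E)$. Then $|V:V_0|=q$, and
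\begin{equation}\label{eq:nat}
[v,t]\notin C(E)\quad\text{for all }v\in V\setminus V_0\text{ and }t\in T\setminus R.
\end{equation}

Each $R'\in\Omega$ comes with a conjugate $V'$ of $V$. Call $R'$ \emph{opposite} to $R$ if $V'\not\le R$. An opposite exists, as otherwise the $N(T)$-conjugates of $V$ would generate a subgroup of $R$ normal in $P$. For an opposite $R'$ we have $V\cap R'=C_V(V')\le V_0$ and $|T:R'|=q$. So $V\cap R'=V_0$ and $T=VR'$, and the relation is symmetric. With $D=R\cap R'$ we get $R=VD$, $R'=V'D$ and $T=VV'D$. An element $vv'd$ outside $R\cup R'$ has square $[v,v']d^2$, which is non-trivial by \eqref{eq:nat}. Thus all involutions of $T$ lie in $R\cup R'$.

The opposite is unique. Indeed, let $R''$ be opposite to $R$. Then $V''\le R'$ by the last remark, so $V'\le R''$. Fix $w\in V''\setminus R$ and let $d\in D$. As $R=V(R\cap R'')$, there is $v\in V$ with $dv\in R''$, and so $[dv,w]=1$. Since $[d,w]\in[D,V'D]\le\Phi(R)$, it follows that $[v,w]$ centralises $E$. By \eqref{eq:nat}, $v\in V_0\le R''$. So $d\in R''$, and $R''=V'D=R'$.

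Hence $\Omega$ is a disjoint union of opposite pairs. Let $\{R_1,R_2\}$ be a pair other than $\{R,R'\}$. Then $V\le R_1$, $V_2\le R$ and $T=V_2R_1$. For $k\in K$ we have $[V_2,k]\le V$, so $V_2^k\not\le R_1$, and $R_2^k=R_2$ by uniqueness. It follows that $K$ fixes $\Omega$ pointwise and centralises $T/R_1$.

Choose members $R_1,\dots,R_n$ from $n$ different pairs, with corresponding conjugates $K_1,\dots,K_n$ of $K$. Each $K_j$ normalises each $K_iT$, so $[K_i,K_j]\le K_iT\cap K_jT=T$ for $i\ne j$. The conjugates of $V$ belonging to the opposites of the $R_i$ show that $T$ maps onto $\prod T/R_i$. Therefore $TK_1\cdots K_n/\bigcap R_i$ is a direct product of $n$ Frobenius groups. Now (R1) gives (1).

An element $g$ as in (2) preserves the set of those $R_1\in\Omega$ for which $K^0$ acts non-trivially on $T/R_1$. This set is $\{R,R'\}$. Identify $K$ with $\mathbb F_q^\times$ so that $\lambda$ acts on $T/R$ as $\lambda^2$ and on $T/R'\cong V/V_0$ as $\lambda^{-1}$. If $R^g=R'$, these $K^0$-modules are isomorphic, so some automorphism of $\mathbb F_q$ inverts $K^0$. As $K^0$ generates the field, this automorphism has order at most $2$. Then $|K^0|\le\sqrt q+1$, a contradiction. This proves (2).

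For (3) we return to the original group, and may assume $R=O_2(N(R))$. By (1) and the definition of a rank one subgroup, $T$ has finite index in every $2$-subgroup of $N(T)$ containing it. In particular, a subgroup $K^0$ of finite index in $K$ centralises $T_1/T$, where $T_1=O_2(N(T))$. By (2), $T_1$ normalises $P$. It centralises $K^0$ modulo $T$, so it induces inner automorphisms on $P/R$. Hence $T_1=T\,C_{T_1}(P/R)$. The second factor is normal in $N(R)=P\,N_{N(R)}(T)$, so it lies in $R$. Thus $T$ is radical, and Lemma~\ref{l:basic}(2) completes the proof.
\end{proof}

\begin{lemma}\label{l:module}
If $U\le T$ has finite index and is normal in $TK$, then $T\cap E\le U$.
\end{lemma}

\begin{proof}
Replace $T$, $R$ and $U$ by their intersections with $E$, and suppose $U<T$. We have $UR=T$, since $T/R$ has no proper $K$-invariant subgroup of finite index. Choose $Q\le R$, normal in $E$, maximal with $QU<T$. Then $Q<R$. Let $V\le R/Q$ be a minimal normal subgroup of $E/Q$. It maps onto $T/QU$. If $V$ were central, then $QU/Q$ would be a complement to it in $T/Q$. By Gasch\"utz' theorem $E/Q$ would split over $V$, although $E$ is perfect.

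So the dual $W$ of $V$ is a non-trivial irreducible module for $L=E/R$, in which we now work. It contains a vector $w\ne0$ which is fixed by $T$ and has a finite $K$-orbit. Let $s\in L$ be an involution normalising $K$. By \cite{Sm}, $W=C_W(T^s)\oplus[W,T]$, and $C_W(T)$ has dimension $1$ over ${\rm End}_L(W)$. In particular $w\in[W,T]$.

Define $f:Z(T/R)\to W/[W,T]$ by $f(z)=z^sw+[W,T]$. Then $f(1)=0$. For $z\ne1$ we have $z^s\in TsKT$, so $f(z)$ is the image of $skw$ for some $k\in K$. Thus $f$ takes finitely many values and vanishes only at $1$. On the other hand, for an $\mathbb F_2$-basis $(z_j)$ the element $(\prod z_j^{x_j})^s$ acts as $\prod(1+x_j(z_j^s-1))$. As the Sylow $2$-subgroups of $E$ are nilpotent, this has finite degree in the $x_j$. So $f$ is given by finitely many polynomials of finite degree in an infinite number of variables. By the Chevalley--Warning theorem it has a second zero, a contradiction.
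\end{proof}

Fix a subgroup $U$ of finite index in $S$ with $N(U)=\tN(U)$, for instance $U=S^\circ$. These conditions on $U$ pass to subgroups of $Y$ containing it. Put $B=N(U)$. Let $\cP$ be the set of subgroups $P$ which have $U$ as a Sylow $2$-subgroup and for which $P/O_2(P)$ is a large Bender group.

\begin{proposition}\label{p:gen}
Every member of $\cP$ is a rank one subgroup. No proper subgroup of $Y$ contains $B$ and all members of $\cP$.
\end{proposition}

\begin{proof}
We start with an observation. Let $P$ be a rank one subgroup with $R=O_2(P)=O_2(N(R))$ and with a Sylow $2$-subgroup $T\simeq U$. Then $T$ is radical and $N(T)\le B$, so $U\le T$. By Lemma~\ref{l:module}, $P^*=U\,O^2(P)$ belongs to $\cP$. Moreover $N(R)=O^2(P)N_{N(R)}(T)$ normalises $P^*$, and $O_2(P^*)\simeq R$. So $P^*$ is a rank one subgroup, and $N(R)\le\langle P^*,B\rangle$.

Now let $P_0\in\cP$ and $R_0=O_2(P_0)$. By (R3), $\tN(R_0)$ normalises a $2$-subgroup $R$ with $R_0\lesssim R$. Any such $R$ is commensurable with $R_0$, because $R\lesssim U$ and $R\cap P_0\le R_0$. So $\tN(R_0)=N(R)$, and we may take $R=O_2(N(R))$. The image of $O^2(P_0)$ in $N(R)/R$ is a large Bender group to which Lemma~\ref{l:rankone} applies. Hence $P=O^2(P_0)R$ is as in the observation. The group $P^*$ contains $P_0$ and has the same order. This proves the first statement.

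Suppose that $M<Y$ contains $B$ and all members of $\cP$. Take $D$ as in Lemma~\ref{l:basic}(4) and put $R=D^\circ$, so that $N(R)\not\le M$. Since $\tN(S)=B\le M$, the group $D$ has infinite index in a Sylow $2$-subgroup of $M$. So $N_M(R)/R$ has infinite $2$-subgroups, by Lemma~\ref{l:basic}(2). Their preimages have larger order than $D$. Therefore $N_M(R)/R$ is weakly embedded in $N(R)/R$.

By Lemma~\ref{l:weak} there is a rank one subgroup $P$ with $O_2(P)=R=O_2(N(R))$. One of its Sylow $2$-subgroups $T$ lies in $M$, and after conjugating in $M$ we have $T\le S$. By Lemma~\ref{l:push}(3), $T\simeq U$. The observation gives $N(R)\le M$, a contradiction.
\end{proof}

\subsection{The identification in characteristic $2$}
Let $P_1,\dots,P_n$ be distinct members of $\cP$, with $n$ finite. Write $R_i=O_2(P_i)$, $E_i=O^2(P_i)$ and $N_{P_i}(U)=U\rtimes K_i$. The $R_i$ are distinct.

\begin{lemma}\label{l:tori}
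For all $i$ and $j$, the group $K_i$ normalises $P_j$, and $[K_i,K_j]\le U$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:push}(1) there are subgroups $K_i^0\le K_i$ and $K_j^0\le K_j$ of finite index which normalise $P_j$ and $P_i$ respectively. Computing in $B/U$, we have $[K_i^0,K_j^0]\le K_j$, and so $[K_i^0,K_j^0,K_j^0]=1$.

Now $K_i$ is the multiplicative group of a field $F$, modulo a subgroup of order at most $3$. An element of $K_j^0$ acts on it as a field automorphism $\varphi$ of odd order. If $\varphi\ne1$, it has at most $3|F|^{1/3}$ fixed points, so the kernel of $(\varphi-1)^2$ has order at most $9|F|^{2/3}$. This is impossible, as the kernel contains $K_i^0$. So $K_i$ centralises $K_j^0$, and it normalises $P_j$ by Lemma~\ref{l:push}(2). By symmetry we may repeat the argument with $K_j^0=K_j$.
\end{proof}

Thus $B_0=UK_1\cdots K_n$ equals $U\rtimes H$, where $H$ is abelian of odd order and normalises each $P_i$. We may take $K_i=H\cap P_i$. The group $R_iH$ is a two-point stabiliser for the action of $P_iH$ on the Sylow $2$-subgroups of $P_i$. By the Frattini argument there is $s_i\in P_i$ which normalises $H$ and interchanges the two points. We say that $A\le U$ \emph{covers} $U/R$ if $AR=U$.

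\begin{lemma}\label{l:ranktwo}
Let $i\ne j$, and let $Q_{ij}$ be the core of $B_0$ in $Y_{ij}=\langle P_i,P_j,H\rangle$. Modulo $Q_{ij}$, one of the following holds.
\begin{enumerate}[\rm(a)]
\item $E_i$ and $E_j$ are commuting Bender groups and $Y_{ij}=E_iE_jH$. In this case put $m_{ij}=2$.
\item The amalgam of $P_iH$ and $P_jH$ is as in the conclusion of Fact~\ref{f:DS}, with $U$ a Sylow $2$-subgroup of $X_0$. In this case let $2m_{ij}$ be the order of the Weyl group of $X_0$.
\end{enumerate}
In both cases $R_iR_j=U$, and moreover:
\begin{enumerate}
\item an $H$-invariant subgroup of $U$ which covers $U/R_i$ and $U/R_j$ also covers $U/(U\cap Q_{ij})$;
\item if $w$ is an alternating word in $s_i,s_j$ of length less than $m_{ij}$ which does not end in $s_i$, then $U\cap U^w$ covers $U/R_i$;
\item $(s_is_j)^{m_{ij}}\in B_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\{i,j\}=\{1,2\}$. The Sylow $2$-subgroup $U\cap Q_{12}$ of $Q_{12}$ lies in $R_1\cap R_2$. By Sylow's theorem the condition $N(U)=\tN(U)$ passes to $Y_{12}/Q_{12}$. So we assume that $Y=Y_{12}$ and $Q_{12}=1$.

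Suppose that $[E_1,R_1]=1$. By Proposition~\ref{p:gen} and Lemma~\ref{l:component}, $E_1$ is a component, and $U=(U\cap E_1)\times R_1$. The perfect group $E_2$ has no non-trivial finite quotient. So $P_2=UE_2$ normalises $E_1$ and induces inner automorphisms on it. If $E_2$ acted non-trivially, $P_2$ would map onto ${\rm Inn}(E_1)$, forcing $R_2=R_1$. Hence $[E_1,E_2]=1$, and $U\cap E_1\le R_2$. Now $R_1\cap R_2=C_{R_2}(E_1)$ is normal in $Y$, so it is trivial. Thus $R_2=U\cap E_1$ centralises $E_2$, and (a) holds. In this case the remaining assertions are immediate.

We may therefore assume that $[E_k,R_k]\ne1$ for $k=1,2$. Then $C_{P_kH}(R_k)$ centralises $P_k/R_k$, so it lies in $B_0$ and equals $Z(R_k)\times O(P_kH)$. The group $O(P_1H)$ centralises $U$, hence $R_2$, and so lies in $O(P_2H)$. By symmetry these two groups are equal, and therefore trivial. So Fact~\ref{f:DS} applies. As $U$ induces inner automorphisms on both $P_k/R_k$, it contains no field automorphism of $X_0$. Thus (b) holds.

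Now $H_0=K_1K_2$ is a Cartan subgroup of $X_0$. Let $U_1,U_2$ be the simple root subgroups with respect to $H_0$, and $L_k\le P_k$ the corresponding Bender groups. Then $s_k\in L_k$ represents a simple reflection, and $R_1R_2=U$. Since the fields are large, $U/\Phi(U)$ is the sum of the two non-isomorphic irreducible $H_0$-modules $U_k/\Phi(U_k)$. This gives (1). For (2), the successive conjugates leading from $U_i$ to $wU_iw^{-1}$ are positive root subgroups in $X_0$. Each of these conjugations takes place in $P_1$ or $P_2$, so it is valid in $Y$.

Before proving (3), we show that $\cP=\{P_1,P_2\}$. A third member $P_3$ would be normalised by $H_0$, by Lemma~\ref{l:tori}. So $R_3\le R_k\Phi(U)$ for $k=1$ or $2$. But what we have proved, applied to $P_k$ and $P_3$, gives $R_kR_3=U$, a contradiction.

Choose a non-simple positive root $\alpha$ of $X_0$ for which $Z=Z(U_\alpha)$ is central in $U$. Put $H_\alpha=C_{H_0}(U_\alpha)$ and $J=C_Y(H_\alpha)$. As the fields are large, $H_\alpha$ has no non-trivial fixed point on the other positive root subgroups. Hence $C_U(H_\alpha)=U_\alpha$, and $H_\alpha$ normalises only two Sylow $2$-subgroups of each $P_k/R_k$. So $U_\alpha$ has finite index in a Sylow $2$-subgroup of $J\cap P_k$.

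We claim that $U_\alpha$ has finite index in a Sylow $2$-subgroup of $J$. By (R3) there is an infinite $2$-subgroup $D$ with $\tN(U_\alpha)\le\tN(Z)\le M:=N(D)$. Then $B_0\le M$. If $M$ contained both $P_1$ and $P_2$, then $D\cap P_1=D\cap U=D\cap P_2$ would be a non-trivial normal subgroup of $Y$ inside $B_0$. So, by Proposition~\ref{p:gen} applied to $M$, one of $U$, $P_1$, $P_2$ is normal in $M$. The quotient has finite Sylow $2$-subgroups. Therefore $U_\alpha$ has finite index in a Sylow $2$-subgroup of $J\cap M$, and the claim follows from Lemma~\ref{l:basic}(2).

The two reduced expressions of the longest element of the Weyl group give indices $k,l$ and alternating words $w,w'$ with the following properties. They end in different letters, their lengths add up to $m_{12}-1$, the words $s_kw$ and $s_lw'$ are alternating, and $U_k^w=U_\alpha=U_l^{w'}$. As in (2), these equalities hold in $Y$. The Bender groups $L_k^w$ and $L_l^{w'}$ lie in $J$ and have Sylow $2$-subgroup $U_\alpha$. By the claim and Lemma~\ref{l:rankone} both are normal in $J$, so they are equal. Each of $s_k^w$ and $s_l^{w'}$ interchanges the two $H$-invariant Sylow $2$-subgroups of this group. So their product lies in $U_\alpha K_k^w\le B_0$. Modulo $H$ this product is $(s_1s_2)^{\pm m_{12}}$, which proves (3).
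\end{proof}

By Proposition~\ref{p:restrained}, the next result contains Theorem~\ref{th:even}. The induction in its proof is that of Niles \cite{Ni}.

\begin{theorem}\label{th:ident}
A simple even group $Y$ with infinite Sylow $2$-subgroups is of Lie type in characteristic $2$.
\end{theorem}

\begin{proof}
Since $B\ne Y$, the set $\cP$ is non-empty. Take $P_1,\dots,P_n$ as above. Put $T_0=N_{B_0}(H)=H\times C_U(H)$ and $N_0=\langle T_0,s_1,\dots,s_n\rangle$. As $C_U(H)=C_{R_i}(H)$, each $s_i$ normalises $T_0$. Also $B_0\cap N_0=T_0$ and $s_i^2\in T_0$. We show that $(B_0,N_0)$ is a $BN$-pair in the group it generates. For this we may work in a finite factor of the ultraproduct in which the conclusions of Lemma~\ref{l:ranktwo} hold.

By Lemma~\ref{l:ranktwo}(3), the Coxeter group $W$ with matrix $(m_{ij})$ maps onto $N_0/T_0$. We claim that
\begin{equation}\label{eq:cover}
\ell(ws_i)>\ell(w)\ \Longrightarrow\ U\cap U^w\text{ covers }U/R_i.
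\end{equation}
We use induction on $\ell(w)$. If $w\ne1$, choose $j$ with $\ell(ws_j)<\ell(w)$. Write $w=w'w''$, where $w''\in\langle s_i,s_j\rangle$ and $w'$ is the shortest element of $w\langle s_i,s_j\rangle$. By induction $A=U\cap U^{w'}$ covers $U/R_i$ and $U/R_j$. By Lemma~\ref{l:ranktwo}(1), $AQ=U$, where $Q=U\cap Q_{ij}$. As $w''$ normalises $Q$, we get
$$U\cap U^{w''}=(U\cap A^{w''})Q\le(U\cap U^w)R_i.$$
Now \eqref{eq:cover} follows from Lemma~\ref{l:ranktwo}(2).

If $\ell(ws_i)>\ell(w)$, then \eqref{eq:cover} gives $wB_0s_i=w(U\cap U^w)R_iHs_i\subseteq B_0ws_iB_0$. Otherwise we apply this to $ws_i$ and use $P_iH=B_0\cup B_0s_iB_0$, obtaining $wB_0s_i\subseteq B_0ws_iB_0\cup B_0wB_0$. Finally, $s_i$ does not normalise $B_0$. So we have a $BN$-pair of rank $n$.

Its Weyl group is a finite Coxeter group, so its diagram is a forest. In case (b) of Lemma~\ref{l:ranktwo} the nodes $i$ and $j$ are joined, since the actions of $s_i$ and $s_j$ on $H$ do not commute. Hence there is a set $I$ of at least $n/2$ indices, any two of which are in case (a). For distinct $i,j\in I$ we have $[E_i,R_i]\le R_i\cap R_j\unlhd P_i$. So $Q=\bigcap_{i\in I}R_i$ is normal in each of these $P_i$, and $E_i$ centralises $R_i/Q$. By Lemma~\ref{l:component}, the groups $E_iQ/Q$ with $i\in I$ are distinct components of $N(Q)/Q$. Thus (R1) bounds $n$.

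So $\cP$ is finite, and we may take $\cP=\{P_1,\dots,P_n\}$. The group generated by $\cP$ is normalised by $B$. By Proposition~\ref{p:gen} it is normal, and so equals $Y$. If $n=1$, then $Y$ is a Bender group. Let $n\ge2$. In case (a), $P_j$ normalises $(E_iQ_{ij})^\infty=E_i$. If the diagram were disconnected, the $E_i$ belonging to one connected component would therefore generate a normal subgroup of $Y$ inside a proper parabolic subgroup. So the $BN$-pair is irreducible, and Fact~\ref{f:BN} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:end}
We first show that Sylow $2$-subgroups of infinite exponent can only come from odd characteristic.

\begin{lemma}\label{l:torus}
Let $G$ be a simple restrained group whose Sylow $2$-subgroup $S$ has a normal elementary abelian subgroup $A$ of order $8$. Suppose that, for every involution $t$, we have $O(C(t))=1$ and all infinite components of $C(t)$ are of Lie type in characteristic $2$. Then $S$ has finite exponent.
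\end{lemma}

\begin{proof}
For $X\le G$ let $\Theta(X)$ be the set of $2$-elements of $X$ which have a $2^n$-th root in $X$ for every finite $n$. By saturation, it is the union of the sets $\Theta(D)$ over the Sylow $2$-subgroups $D$ of $X$. If $D_0\unlhd D$ is as in (R2), then $\Theta(D)=\bigcap_nZ(D_0)^{2^n}$. This is an abstract divisible abelian normal subgroup of $D$ which centralises $D_0$. Suppose that $S$ has infinite exponent. By saturation $\Theta(S)$ contains a non-trivial internal normal subgroup of $S$, and hence an involution $r\in Z(S)$.

Let $t$ be an involution, $D$ a Sylow $2$-subgroup of $C(t)$, and $Q=O_2(C(t))$. Being divisible, $\Theta(D)$ normalises all components of $C(t)$ and centralises the finite ones. In an infinite component it centralises a subgroup of finite index in a Sylow $2$-subgroup, so it induces inner automorphisms from that Sylow subgroup. These form a group of finite exponent, so the action is trivial. Since $[Q,\Theta(D),\Theta(D)]=1$, the group induced on $Q/\Phi(Q)$ has exponent at most $2$, and is trivial too. As $O(C(t))=1$, the elements of $C(t)$ which centralise $E(C(t))$ and $Q/\Phi(Q)$ form a normal $2$-subgroup. Hence $\Theta(D)\le Q$. It follows that $\Theta_t:=\Theta(C(t))$ equals $\Theta(Q)$ and is a divisible abelian group.

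For a four-group $V\le S$, let $\Theta_V$ be the abstract group generated by the $\Theta_v$ with $1\ne v\in V$. Suppose that $V$ centralises $t$. In $\mathbb Z[V]$ we have $2=\sum_{v\ne1}(1+v)-\sum_vv$. So $\Theta_t$ is generated by the divisible groups $\{xx^v:x\in\Theta_t\}\le\Theta_t\cap\Theta_v$, for $1\ne v\in V$. Therefore $\Theta_V=\Theta_{V'}$ whenever $V$ and $V'$ commute. Because of $A$, any two four-subgroups of $S$ are joined by a chain of four-groups in which neighbours commute. So $\Theta^*=\Theta_V$ does not depend on $V$.

For $1\ne t\in A$ we may take $V$ to be a complement to $\langle t\rangle$ in $A$. This shows that $\Theta^*$ is generated by divisible groups of $2$-elements, each centralising a four-subgroup of $A$. Two such four-groups share an involution $a$, so any two of the generating groups lie in a common $\Theta_a$ and commute. Thus $\Theta^*$ is divisible abelian. It contains $\Theta_r$, which contains $r$. So it centralises $r$, and $\Theta^*=\Theta_r$.

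Let $D\in\mathcal A$. If $D$ contains a four-group, then $N(D)$ permutes its four-subgroups and normalises $\Theta^*$. Otherwise $r$ is the only involution of $D$, and $N(D)$ again normalises $\Theta^*$. Apply (R3) to the family of $2$-subgroups containing $\Theta^*$. We obtain an infinite normal subgroup of $S$ whose normaliser controls fusion. Its centre is strongly closed, so $S$ has finite exponent by Fact~\ref{f:gold}, a contradiction.
\end{proof}

\begin{lemma}\label{l:step}
Let $G$ be an infinite non-abelian simple restrained group. Suppose that, for every involution $t$, the simple quotient of each $2$-component of $C(t)$ is finite or of Lie type. Then $G$ is of Lie type.
\end{lemma}

\begin{proof}
Suppose not. By (R1), $G$ is not alternating, so Fact~\ref{f:odd} applies. Assume that some $C(t)$ has an infinite component of odd characteristic. Its simple quotient is a section of a standard subgroup $L$. Then $L/Z(L)$ is infinite and of Lie type, so by (R1) it has finite rank and its field is infinite. By \cite[Theorem 0.2]{LP}, an infinite non-abelian simple section of a linear group in characteristic $2$ is of Lie type in characteristic $2$. So $L$ has odd characteristic, contrary to Fact~\ref{f:odd}(4).

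Hence Lemma~\ref{l:torus} applies and $G$ is even. By Theorem~\ref{th:ident} its Sylow $2$-subgroups are finite. Let $t$ be an involution. All components of $C(t)$ are now finite and $O(C(t))=1$. So the generalised Fitting subgroup of $C(t)$ is finite, and therefore $C(t)$ is finite. This contradicts the Brauer--Fowler theorem.
\end{proof}

\begin{proposition}\label{p:socle}
Let $G$ be a hyperfinite group which has finite centraliser dimension or satisfies icc$^0$, and which has no non-trivial abelian normal subgroup. Then its socle is a direct product of finitely many definable simple groups, each of which is finite or a (twisted) Chevalley group over a pseudofinite field.
\end{proposition}

\begin{proof}
By Proposition~\ref{p:restrained}, $G$ is restrained, so its socle has finitely many simple factors. Consider pairs $(X,L)$, where $X$ is a $2$-subgroup generated by finitely many elements and $L$ is a $2$-component of $C(X)$ whose simple quotient $\bar L$ is infinite and not of Lie type. Suppose that there is such a pair. As $c(G)$ is finite, we can choose it with $C(X)$ minimal up to finite index.

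Let $t\in L$ be a $2$-element whose image $\bar t\in\bar L$ is an involution. The image of $C_L(t)$ is normal in $C_{\bar L}(\bar t)$, with quotient a $2$-group. So each $2$-component of $C_{\bar L}(\bar t)$ is the image of a $2$-component of $C_L(t)$, and the latter is a $2$-component of $C(X,t)$. Since $\bar t$ has infinitely many conjugates, $C(X,t)$ has infinite index in $C(X)$. By minimality Lemma~\ref{l:step} applies to $\bar L$, a contradiction.

Taking $X=1$, we see that each infinite factor of the socle is of Lie type, and of finite rank by (R1). It is therefore a (twisted) Chevalley group over a pseudofinite field \cite{Mac}, and it is the square of one of its conjugacy classes \cite{EG}. So the socle is a finite product of definable normal subsets of $G$, and its factors are definable in it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Assume (1) or (2), and let $G^*\equiv G$ be hyperfinite. It is non-abelian and definably simple. A non-trivial element $a$ of an abelian normal subgroup would give the definable abelian normal subgroup $Z(C(a^{G^*}))$, which is impossible. By Proposition~\ref{p:socle}, $G^*$ equals its socle and is a (twisted) Chevalley group over a pseudofinite field. By \cite[Chapter 5]{Ry} so is $G$.

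A group as in (4) is linear, which gives (1). It is supersimple of finite SU-rank \cite{Ry,Mac}, which gives (3). Finally, (3) implies (2) by \cite[Section 2.3]{KW}. None of these last steps involves CFSG.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Apply Proposition~\ref{p:socle} to an ultraproduct of infinitely many counterexamples.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
Groups with a simple theory satisfy icc$^0$, so the first statement follows from Theorem~\ref{th:main}.

For the second, let $G$ be hyperfinite and stable, so that it has finite centraliser dimension. The ultraproduct $R$ of the soluble radicals of the $G_i$ is soluble by \cite{Kh}. It is then the largest soluble normal subgroup of $G$, and so is definable (see \cite[Section 2]{KW}). Proposition~\ref{p:socle} applies to the stable group $G/R$. A (twisted) Chevalley group over a pseudofinite field interprets that field and is unstable \cite{Mac}. So the socle of $G/R$ is finite, and hence so is $G/R$. Having a definable soluble subgroup of finite index is preserved by elementary equivalence.
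\end{proof}

\end{document}
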